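\documentclass[12pt,a4paper]{amsart}

\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corr}[theorem]{Corollary}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\title{The simulation conjecture for random permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a uniform random permutation of $N$ points, and let $f(\pi)$ be the acceptance probability of a quantum algorithm which makes $T$ queries to $\pi$ and $\pi^{-1}$. We show that a classical decision tree of depth $O((T/\eps)^8\log^3(1/\eta))$ finds $f(\pi)$ up to an error of $\eps$ with probability at least $1-\eta$. The bound does not depend on $N$, and it also holds for any number of independent random permutations and perfect matchings.
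\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite graph in which every component is a complete bipartite graph $K_{N,N}$ or a complete graph $K_{2N}$, where $N$ may depend on the component. Let $\Omega$ be the set of perfect matchings of $G$. We regard matchings as sets of edges, and for $\pi\in\Omega$, we write $\pi(v)$ for the partner of the vertex $v$.

If $G=K_{N,N}$, then $\pi$ is a permutation, and asking for $\pi(v)$ means evaluating this permutation or its inverse, according to the side containing $v$. Many copies of $K_{N,N}$ give the ideal cipher model, copies of $K_{2N}$ describe an edge colored regular multigraph, and copies of $K_{2,2}$ encode a string of bits.

A \emph{decision tree} adaptively asks for the partners of vertices, and then outputs a real number. Its \emph{depth} is the maximum number of questions. A \emph{quantum algorithm with $T$ queries} starts from a fixed state, and applies fixed unitary operators interleaved with $T\ge 1$ copies of
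\[O_\pi:|v,a,z\rangle\mapsto|v,a\oplus\pi(v),z\rangle,\]
where the vertices are labelled by binary strings. Then it accepts or rejects according to a projective measurement. Below, $\log$ is the base $2$ logarithm, and $C$ stands for absolute constants.

We prove that on almost all inputs, the two models are polynomially equivalent.

\begin{theorem}\label{thm1}
Let $f(\pi)$ be the acceptance probability of a quantum algorithm with $T$ queries, and let $0<\eps,\eta\le 1/2$. There is a decision tree $g$ of depth at most
\[C\,(T/\eps)^8\log^3(1/\eta)\]
such that for a uniform random $\pi\in\Omega$, we have
\[\PP(|f(\pi)-g(\pi)|>\eps)\le\eta.\]
\end{theorem}

For independent bits, the existence of such a tree of depth polynomial in $T$, $1/\eps$ and $1/\eta$ is the simulation conjecture of Aaronson and Ambainis \cite{aa}. It was recently proved by Turturean \cite{tur}, see also \cite{expo,hmp}. A strong form for bits, with polylogarithmic dependence on $1/\eta$, was proposed in \cite{bdst} and obtained by Cakan, Khurana and Tomer~\cite{ckt}. For permutations, Dafni, Filmus, Lifshitz, Lindzey and Vinyals \cite{dfllv} showed that the approximate degree and the decision tree complexity of a Boolean function are polynomially related. This covers algorithms which have bounded error on \emph{every} permutation. If there are only forward queries, then results about random functions can be transferred to permutations by a theorem of Zhandry \cite{zha}, at the price of an additive error $O(T^3/N)$, see for example \cite[Section 8]{eve}. This transfer does not allow inverse queries. To our knowledge, the case of inverse queries was open even with polynomial dependence on $1/\eta$.

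Our approach comes from the proof of the BK inequality for random matchings by M\'esz\'aros \cite{mes}, which builds on \cite{bj}. He partitions the pairs of matchings into Boolean cubes by switching along alternating paths, and applies Reimer's butterfly lemma~\cite{reimer} in each cube. We replace Reimer's lemma with a related inequality of Turturean. This does not work for perfect matchings directly, because two independent ones differ along a few very long cycles. So we first delete a small fraction of the edges, in such a way that the cycles break into short paths and switching still preserves the measure.

Applying Theorem \ref{thm1} with $2^{-\kappa}\eta$ in place of $\eta$ and taking a union bound, as in \cite{ckt}, we can handle an additional input. This input may even be advice depending on $\pi$.

\begin{corr}\label{coraux}
For each $z\in\{0,1\}^\kappa$, let $f_z$ be the acceptance probability of a quantum algorithm with $T$ queries. There are decision trees $g_z$ of depth at most $C(T/\eps)^8(\kappa+\log(1/\eta))^3$ such that
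\[\PP\big(|f_z(\pi)-g_z(\pi)|\le\eps\text{ for all }z\big)\ge 1-\eta.\]
\end{corr}

Theorem \ref{thm1} extends beyond quantum algorithms. A \emph{weight system} assigns to each $\pi\in\Omega$ a nonnegative function $w_\pi$ on the edges of $G$, which vanishes outside $\pi$ and has sum at most $1$. For a set $B$ of edges, $w_\pi(B)$ is the total weight of $B$. We call $f:\Omega\to\mathbb{R}$ \emph{$(\gamma,\eps)$-certified} if there is a weight system such that for all $\pi,\sigma\in\Omega$,
\begin{equation}\label{cert}
w_\pi(\pi\setminus\sigma)\le\gamma\quad\text{implies}\quad|f(\pi)-f(\sigma)|\le\eps.
\end{equation}
This is the analogue of the fractional certificates of Lovett and Zhang \cite{lz}.

\begin{theorem}\label{thm2}
Let $0<\gamma\le 1$ and $0<\eta\le1/2$. If $f$ is $(\gamma,\eps)$-certified, then there is a decision tree $g$ of depth at most $C\gamma^{-4}\log^3(1/\eta)$ such that
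\[\PP(|f(\pi)-g(\pi)|>2\eps)\le\eta.\]
\end{theorem}

A function on the symmetric group $S_N$ has \emph{degree at most $d$} if it is a polynomial of degree at most $d$ in the indicators of the events $\pi(i)=j$. For bounded functions of low degree, we lose a power of $\log N$.

\begin{theorem}\label{thm3}
Let $N\ge2$, $d\ge1$ and $0<\eps,\eta\le1/2$. If $f:S_N\to[0,1]$ has degree at most $d$, then there is a decision tree $g$ of depth at most
\[C\,d^8\eps^{-4}\log^4 N\,\log^3(1/\eta),\]
which queries $\pi$ and $\pi^{-1}$, such that $\PP(|f(\pi)-g(\pi)|>\eps)\le\eta$.
\end{theorem}

Finally, we consider inputs which are not uniform. Assume that the components of $G$ are $K_{N_r,N_r}$, $r=1,\dots,R$, and let $N=\max_r N_r\ge2$. A random element $\xi$ of $\Omega$ is \emph{$\delta$-dense} if
\[\PP(M\subseteq\xi)\le\PP(M\subseteq\pi)^{1-\delta}\]
for every matching $M$, where $\pi$ is uniform. Liu, Mutreja and Yuen \cite[Conjecture~1.5]{lmy} conjectured that for fixed $R$, a quantum algorithm distinguishes $\xi$ from $\pi$ with advantage at most $\mathrm{poly}(T,\log N)\,\mathrm{poly}(\delta)$. They also asked for weaker versions of this statement.

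\begin{corr}\label{cordense}
Let $f$ be as in Theorem \ref{thm1}. Assume that $\xi$ is $\delta$-dense, and that it takes each value with probability at most $2^\kappa/|\Omega|$. Then for all $0<\eps\le1/2$,
\[|\EE f(\xi)-\EE f(\pi)|\le 4\eps+C\delta\,(T/\eps)^8(\kappa+\log(1/\eps))^3\log N.\]
\end{corr}

For small $\delta$, the choice $\eps=\delta^{1/10}$ gives the bound $O(T^8(\kappa+1)^3\delta^{1/10}\log N)$. So the conjecture holds whenever the entropy deficiency $\kappa$ is polynomial in $T$ and $\log N$. We do not prove it for general $\kappa$.

\section{The proofs}

\subsection{The query weights of a quantum algorithm}\label{secweights}

We first recall the hybrid argument of Bennett, Bernstein, Brassard and Vazirani \cite{bbbv}. Let $\psi_t$ be the state of the algorithm just before the $t$th query, when the oracle is $O_\pi$. Choose $t\in\{1,\dots,T\}$ uniformly, and measure the first register of $\psi_t$. For $e\in\pi$, let $w_\pi(e)$ be the probability that we see an endpoint of $e$. This defines a weight system.

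Let $\sigma\in\Omega$. We have $\pi(v)\ne\sigma(v)$ exactly when $v$ is an endpoint of an edge of $\pi\setminus\sigma$. If $\Pi$ is the projection onto the states with such a vertex in the first register, then $O_\pi-O_\sigma=(O_\pi-O_\sigma)\Pi$. Replace the copies of $O_\pi$ by $O_\sigma$ one by one, starting from the last. We see that the two final states are at distance at most
\[\sum_{t=1}^T2\|\Pi\psi_t\|\le2T\sqrt{w_\pi(\pi\setminus\sigma)}.\]
Hence $|f(\pi)-f(\sigma)|\le4T\sqrt{w_\pi(\pi\setminus\sigma)}$, so $f$ is $((\eps/8T)^2,\eps/2)$-certified. The same argument applies to controlled oracles, and to the in-place oracle $|v\rangle\mapsto|\pi(v)\rangle$.

\subsection{The proof of Theorems \ref{thm1} and \ref{thm2}}

By Subsection \ref{secweights}, Theorem \ref{thm1} is a special case of Theorem \ref{thm2}, so we prove the latter.

Each question of a decision tree reveals an edge of $\pi$. We only consider trees which never ask about an endpoint of an edge revealed earlier. Let $Q(\pi)$ be the set of all the revealed edges, so $|Q(\pi)|$ is the number of questions. We call a weight system \emph{$\tau$-light} if for every $m$ and every decision tree of depth at most $m$, we have
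\[\EE\, w_\pi(Q(\pi))\le\tau m.\]
We will show that a function certified by a light weight system is concentrated. Then we construct a tree such that the weight system is light at every leaf.

\smallskip

Let $\mathcal{M}$ be the set of all matchings of $G$, and fix $0<p\le1$. In a component with $2N$ vertices, give each edge the activity $1/(p^2N)$. Let $\nu$ be the probability measure on $\mathcal{M}$ for which $\nu(M)$ is proportional to the product of the activities of the edges of~$M$. Under $\nu$, the components are independent. In a given component, the matching has $N-J$ edges for some random $J$, and given $J$, it is uniform.

The automorphisms of a component act transitively on its matchings of a given size. So we can sample from $\nu$ as follows. Take a uniform $\sigma\in\Omega$. In each component, independently of $\sigma$ and of the other components, draw $J$, and then delete a uniform random set of $J$ edges of $\sigma$ in that component. We call the result the \emph{thinning} of $\sigma$.

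\begin{lemma}\label{lemmaJ}
In a component with $2N$ vertices, we have
\[\EE J\le pN\qquad\text{and}\qquad\EE\,\frac{N+1}{J+1}\le\frac3p.\]
In particular, given $\sigma$, each edge of $\sigma$ is deleted with probability at most $p$.
\end{lemma}
\begin{proof}
The number of matchings with $N-j$ edges is $\binom Nj^2(N-j)!$ in $K_{N,N}$, and it is $\binom{2N}{2j}(2N-2j-1)!!$ in $K_{2N}$. For $j\ge1$, let $a_j=j$ in the first case and $a_j=2j-1$ in the second, and let $a_0=0$. Then $j\le a_j\le2j$, and
\begin{equation}\label{rec}
(j+1)a_{j+1}\PP(J=j+1)=p^2N(N-j)\PP(J=j)\qquad(0\le j\le N).
\end{equation}
Summing over $j$, we get $\EE J^2\le\EE Ja_J\le p^2N^2$, which gives the first bound. If we divide (\ref{rec}) by $j+1$ before summing, then we get
\[\EE\,\frac{N+1}{J+1}=1+\EE\,\frac{N-J}{J+1}=1+\frac{\EE a_J}{p^2N}\le1+\frac2p\le\frac3p.\qedhere\]
\end{proof}

For $M,M'\in\mathcal{M}$, the symmetric difference $M\Delta M'$ is a vertex disjoint union of alternating paths and cycles. We call their edge sets the \emph{blocks} of the pair $(M,M')$.

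\begin{lemma}\label{lemmapath}
Let $w$ be $\tau$-light. Fix $M\in\mathcal{M}$ and $e\in M$. Let $M'$ be the thinning of a uniform $\sigma\in\Omega$. Let $P(e)$ be the block of $(M,M')$ containing $e$, and let $P(e)=\emptyset$ if $e\in M'$. Then
\[\EE\, w_\sigma(P(e)\cap M')\le6\tau/p.\]
\end{lemma}
\begin{proof}
Let $v$ be an endpoint of $e$, and suppose that its component has $2N$ vertices. Starting from $v_1=v$, we walk along $\sigma$ and $M$ alternately. That is, let $e_i$ be the edge of $\sigma$ at $v_i$. If $\sigma(v_i)$ has a partner in $M$, and this partner is not $v$, then we call it $v_{i+1}$. Otherwise we stop. This gives distinct edges $e_1,\dots,e_\ell$. Let $Q_m=\{e_i:\ i\le\min(\ell,m)\}$. Since $M$ is fixed, $Q_m$ is the set of edges revealed by a decision tree of depth at most~$m$. Thus $\EE\, w_\sigma(Q_m)\le\tau m$.

Extend $e_1,\dots,e_\ell$ to a list of all the $N$ edges of $\sigma$ in this component, by a rule which does not look at $M'$. Let $L$ be the position of the first deleted edge in the list, and let $L=N+1$ if $J=0$. Given $\sigma$ and $J$, the deleted positions form a uniform $J$ element subset of $\{1,\dots,N\}$. So $L$ is independent of $\sigma$, and $\EE(L\mid J)=(N+1)/(J+1)$. By Lemma~\ref{lemmaJ},
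\[\EE\, w_\sigma(Q_L)\le\tau\,\EE L\le3\tau/p.\]
If we follow $P(e)$ from $v$ away from $e$, then all the edges of $M'$ that we meet are in $Q_L$. Adding up the bounds for the two endpoints of $e$ gives the statement.
\end{proof}

Next we need an inequality on the Boolean cube. For $x\in\{0,1\}^n$ and $S\subseteq[n]=\{1,\dots,n\}$, let $x^S$ be obtained from $x$ by flipping the coordinates in $S$, and let $\bar x=x^{[n]}$. Let $A\subseteq\{0,1\}^n$ and $x\in A$. We say that $F\subseteq[n]$ is \emph{free} at $x$ if $x^S\in A$ for all $S\subseteq F$. We define
\[D_A(x)=\max_{F\text{ free at }x}\ \min\{|S|:\ S\subseteq[n]\setminus F,\ \bar x^S\in A\}.\]
Here the empty set is always free, and $S=[n]\setminus F$ is always allowed in the minimum.

The next lemma is a form of Turturean's antipodal routing lemma \cite{tur,expo}. Neither the lemma nor the determinant method used for it is ours, see also \cite{hmp}. We give a proof to keep the paper self-contained.

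\begin{lemma}[Turturean]\label{lemmacube}
For every $A\subseteq\{0,1\}^n$, we have
\[\sum_{x\in A}D_A(x)\le\sum_{x\in A}|\{i\in[n]:\ x^{\{i\}}\notin A\}|.\]
\end{lemma}
\begin{proof}
We may assume that $A\neq\emptyset$. Let $m_i$ be the number of unordered pairs $\{x,x^{\{i\}}\}$ contained in $A$, and let $m=\sum_i m_i$. The right hand side equals $n|A|-2m$.

Consider the $A\times A$ matrix $H$ over $\mathbb{Q}[t_1,\dots,t_n]$ with entries
\[H_{z,x}=\prod_{i:\,z_i=x_i}t_i.\]
If $x$ and $x^{\{i\}}$ are both in $A$, then the sum of their columns is divisible by $t_i+1$, and the difference is divisible by $t_i-1$. For a fixed $i$ these pairs are disjoint, so $(t_i^2-1)^{m_i}$ divides $\det H$. These factors are coprime for different $i$, so their product also divides $\det H$.

From now on, set all the variables equal to $t$. The diagonal entries of $H$ are $t^n$, and all other entries have smaller degree. Thus $\det H$ is a nonzero polynomial of degree $n|A|$, and it is divisible by $(t^2-1)^m$. So it vanishes at $t=0$ to order at most $n|A|-2m$.

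For each $x\in A$, choose a free set $F_x$ attaining the maximum in $D_A(x)$. Let $W$ be the $A\times A$ matrix whose column $x$ has the entry $(-t)^{|S|}$ in row $x^S$ for each $S\subseteq F_x$, and zeros elsewhere. All these rows exist, because $F_x$ is free. At $t=0$, the matrix $W$ is the identity, so $\det H$ and $\det(HW)$ vanish at $0$ to the same order. We have
\[(HW)_{z,x}=\prod_{i\notin F_x}t^{\mathbf 1(z_i=x_i)}\prod_{i\in F_x}\left(t^{\mathbf 1(z_i=x_i)}-t\cdot t^{\mathbf 1(z_i\ne x_i)}\right).\]
A factor of the second product is $0$ if $z_i=x_i$, and it is $1-t^2$ otherwise. So the entry is zero unless $z=\bar x^S$ for some $S\subseteq[n]\setminus F_x$, in which case it is divisible by $t^{|S|}$. Therefore, column $x$ of $HW$ is divisible by $t^{D_A(x)}$, and $\det H$ vanishes at $0$ to order at least $\sum_xD_A(x)$.
\end{proof}

We transfer this inequality to matchings as in \cite{mes}. Let $P_1,\dots,P_n$ be the blocks of $(M,M')$. For $S\subseteq[n]$, let
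\[M^S=M\Delta\bigcup_{i\in S}P_i\qquad\text{and}\qquad M'^S=M'\Delta\bigcup_{i\in S}P_i.\]
These are matchings, with the same union, intersection and blocks as $M$ and $M'$. So the classes $\{(M^S,M'^S):\ S\subseteq[n]\}$ partition $\mathcal{M}\times\mathcal{M}$, and $\nu\times\nu$ is constant on each class. The first matchings of the pairs in a class form a copy of $\{0,1\}^n$. Since $M'^S=M^{[n]\setminus S}$, the second matching of a pair is the antipode of the first one.

Let $\mathcal{A}\subseteq\mathcal{M}$. For $M\in\mathcal{A}$, let $D_{\mathcal A}(M,M')$ be the value $D_A(M)$ in the cube of the pair $(M,M')$, where $A$ is the intersection of $\mathcal{A}$ with this cube. For $M\notin\mathcal{A}$, let $D_{\mathcal A}(M,M')=0$. Apply Lemma \ref{lemmacube} in each class. For independent $M$ and $M'$ with law~$\nu$, we obtain
\begin{equation}\label{switch}
\EE\, D_{\mathcal A}(M,M')\le\EE\,|\{i:\ M\in\mathcal{A},\ M^{\{i\}}\notin\mathcal{A}\}|.
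\end{equation}

We say that $X,Y\subseteq\Omega$ are \emph{$\gamma$-separated} if there are no $\pi\in X$, $\sigma\in Y$ and $Z\in\mathcal{M}$ such that $w_\pi(\pi\setminus Z)\le\gamma$ and $w_\sigma(\sigma\setminus Z)\le\gamma$.

\begin{lemma}\label{lemmaconc}
Let $k$ be a positive integer, let $0<\gamma\le1$, and let $\tau=2^{-17}\gamma^4k^{-2}$. Assume that $w$ is $\tau$-light, the sets $X$ and $Y$ are $\gamma$-separated, and $|Y|\ge|\Omega|/2$. Then $|X|\le2^{1-k}|\Omega|$.
\end{lemma}
\begin{proof}
We may assume that $X\ne\emptyset$. Set
\[p=\gamma/16\qquad\text{and}\qquad b=2^{10}\tau/\gamma=2^{-7}\gamma^3k^{-2}.\]
For $Z\in\mathcal{M}$, let
\[h(Z)=\min_{\pi\in X}w_\pi(\pi\setminus Z),\]
and fix a minimizer $\pi_Z$. Let $M$ have law $\nu$, and let $\Phi(t)=\PP(h(M)\le t)$. We can realize $M$ as the thinning of a uniform $\pi$. By Lemma \ref{lemmaJ} and Markov's inequality, given $\pi$, we have $w_\pi(\pi\setminus M)\le\gamma/2$ with probability at least $7/8$. Thus
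\begin{equation}\label{start}
\Phi(\gamma/2)\ge\frac78\cdot\frac{|X|}{|\Omega|}.
\end{equation}

Independently of $M$, let $\sigma$ be uniform, and let $M'$ be its thinning. For the blocks $P_1,\dots,P_n$ of $(M,M')$, we define
\[u_i=w_{\pi_M}(P_i\cap M)\qquad\text{and}\qquad u'_i=w_\sigma(P_i\cap M').\]
Then $\sum_iu_i\le1$, and for all $S\subseteq[n]$,
\begin{equation}\label{lip}
h(M^S)\le h(M)+\sum_{i\in S}u_i,\qquad w_\sigma(\sigma\setminus M'^S)\le w_\sigma(\sigma\setminus M')+\sum_{i\in S}u'_i.
\end{equation}
Moreover, $\sum_iu_iu'_i=\sum_{e\in M}w_{\pi_M}(e)\,w_\sigma(P(e)\cap M')$. So Lemma \ref{lemmapath} gives
\[\EE\Big(\sum_iu_iu'_i\ \Big|\ M\Big)\le\frac{96\tau}{\gamma}\le\frac b8.\]
Let $\mathcal{G}$ be the event that
\[\sigma\in Y,\qquad w_\sigma(\sigma\setminus M')\le\gamma/2\qquad\text{and}\qquad\sum_iu_iu'_i\le b.\]
By Markov's inequality, $\PP(\mathcal{G}\mid M)\ge\frac12-\frac18-\frac18=\frac14$.

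For $0\le s\le\gamma$, let $\mathcal{A}_s=\{Z\in\mathcal{M}:\ h(Z)\le s\}$. We claim that on the event $\mathcal{G}$,
\begin{equation}\label{lower}
D_{\mathcal{A}_s}(M,M')\ge\frac{\gamma}{2b}\,(s-h(M))_+.
\end{equation}
We may assume that $r=s-h(M)$ is positive. Let $F=\{i:\ u'_i\ge b/r\}$. Then
\[\sum_{i\in F}u_i\le\frac rb\sum_iu_iu'_i\le r,\]
so $F$ is free at $M$ by (\ref{lip}). Now let $S\subseteq[n]\setminus F$ be such that $M'^S\in\mathcal{A}_s$. We have $h(M'^S)\le\gamma$ and $\sigma\in Y$, so separation gives $w_\sigma(\sigma\setminus M'^S)>\gamma$. By (\ref{lip}), this implies
\[\frac\gamma2<\sum_{i\in S}u'_i\le|S|\,\frac br,\]
which proves (\ref{lower}).

From (\ref{switch}), (\ref{lip}) and (\ref{lower}), it follows that for $0\le s\le\gamma$,
\[\frac{\gamma}{8b}\,\EE(s-h(M))_+\le\EE\,|\{i:\ h(M)\le s<h(M)+u_i\}|.\]
Integrate this over $s\in[0,t]$, where $t\le\gamma$. On the right hand side, the index $i$ contributes at most $u_i$, and it contributes nothing if $h(M)>t$. Therefore,
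\[\Phi(t)\ge\frac{\gamma}{16b}\,\EE(t-h(M))_+^2\ge\frac{\gamma}{16b}\left(\frac{\gamma}{2k}\right)^2\Phi\left(t-\frac{\gamma}{2k}\right)=2\,\Phi\left(t-\frac{\gamma}{2k}\right).\]
Using this $k$ times, we get $1\ge\Phi(\gamma)\ge2^k\Phi(\gamma/2)$. Together with (\ref{start}), this proves the lemma.
\end{proof}

Now let $f$ be $(\gamma,\eps)$-certified with the weight system $w$. Let $k=\lceil\log(5/\eta)\rceil$ and $\tau=2^{-17}\gamma^4k^{-2}$. Ignoring the outputs, there are finitely many decision trees. Choose one which maximizes
\[\EE\big(w_\pi(Q(\pi))-\tau|Q(\pi)|\big).\]

Consider a leaf of this tree, and let $B$ be the set of edges revealed there. Let $G_B$ be obtained from $G$ by removing the endpoints of these edges. This graph has the same form as $G$. Given that we reach this leaf, $\pi\setminus B$ is a uniform perfect matching of $G_B$. The restrictions of the functions $w_\pi$ to $G_B$ form a weight system. It is $\tau$-light, since otherwise we could increase the expectation above by attaching a further tree to the leaf.

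At this leaf, we output a median $c$ of the conditional distribution of $f(\pi)$. Let
\begin{align*}
X&=\{\pi\setminus B:\ B\subseteq\pi\in\Omega,\ f(\pi)>c+2\eps\},\\
Y&=\{\sigma\setminus B:\ B\subseteq\sigma\in\Omega,\ f(\sigma)\le c\}.
\end{align*}
These sets are $\gamma$-separated in $G_B$. Indeed, suppose that $\pi\setminus B$, $\sigma\setminus B$ and a matching $Z$ of $G_B$ violate the definition. Every matching of $G$ extends to a perfect matching, so there is a $\rho\in\Omega$ containing $B\cup Z$. Then $w_\pi(\pi\setminus\rho)\le\gamma$ and $w_\sigma(\sigma\setminus\rho)\le\gamma$. By (\ref{cert}), we get $|f(\pi)-f(\sigma)|\le2\eps$, which is a contradiction. Apply Lemma \ref{lemmaconc} in $G_B$, and then repeat the argument for $-f$. We see that at every leaf,
\begin{equation}\label{leaf}
\PP\big(|f(\pi)-c|>2\eps\ \big|\ B\subseteq\pi\big)\le4\cdot2^{-k}.
\end{equation}

It remains to control the depth. Stopping at an internal node cannot increase the expectation that we maximized. So given that we reach a node, $\tau$ times the expected number of further questions is at most the expected weight of the edges revealed later, which is at most $1$. By Markov's inequality, we ask more than $\lceil2/\tau\rceil$ further questions with conditional probability at most $1/2$. This holds at every node, so
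\begin{equation}\label{depth}
\PP\big(|Q(\pi)|>k\lceil2/\tau\rceil\big)\le2^{-k}.
\end{equation}
A similar repeated use of Markov's inequality appears in \cite{ckt}.

Cut the tree at depth $k\lceil2/\tau\rceil\le2^{19}k^3\gamma^{-4}$, and output $0$ at the new leaves. By (\ref{leaf}) and (\ref{depth}), the error is larger than $2\eps$ with probability at most $5\cdot2^{-k}\le\eta$. Since $k\le5\log(1/\eta)$, Theorem \ref{thm2} follows.

\subsection{The proof of Theorem \ref{thm3}}

We may assume that $d\le N$. Let $m=\lceil d\log N\rceil$ and $K=16emd$. We show that $f$ is $(\eps/2K,\eps)$-certified for every $\eps>0$. Then it is enough to apply Theorem \ref{thm2} with $\eps/2$ in place of $\eps$.

Fix $\pi\in S_N$. Let $\sigma$ be a random permutation with an arbitrary law, and let $\alpha=\max_i\PP(\sigma(i)\ne i)$. We claim that
\begin{equation}\label{markov}
|\EE f(\pi\sigma)-f(\pi)|\le K\alpha.
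\end{equation}
We may assume that $\alpha>0$. Let $U$ be the space of functions of degree at most $d$, with the $L^2$ norm of the uniform measure. It is spanned by the functions $\rho\mapsto\mathbf 1(\rho(I)=I')$, where $I$ and $I'$ are $d$-tuples of distinct points. So $\dim U\le N^{2d}$. Since $U$ is translation invariant, the sum of the squares of the members of an orthonormal basis is the constant $\dim U$. Hence
\begin{equation}\label{sup}
\|g\|_\infty\le N^d\|g\|_2\qquad\text{for all }g\in U.
\end{equation}

Consider the operator $(\Lambda g)(\rho)=\EE g(\rho\sigma)-g(\rho)$. Under right translations, $U$ is an orthogonal sum of irreducible representations, and each of these occurs in the permutation representation on $d$-tuples of distinct points. In the latter, the average of $\sigma$ acts by a doubly stochastic matrix with diagonal entries at least $1-d\alpha$. After we subtract the identity, all the absolute row and column sums are at most $2d\alpha$. Thus the norm of $\Lambda$ on $U$ is at most $2d\alpha$.

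Let $\varphi(t)=(e^{t\Lambda}f)(\pi)$. As $\Lambda$ generates a Markov chain, $0\le\varphi(t)\le1$ for $t\ge0$. By (\ref{sup}), we have $|\varphi^{(j)}(0)|\le N^d(2d\alpha)^j$. Let $t_0=m/(4ed\alpha)$. On $[0,t_0]$, the Taylor polynomial of $\varphi$ of degree $m$ differs from $\varphi$ by at most
\[N^d\sum_{j>m}\frac{(m/2e)^j}{j!}\le N^d\sum_{j>m}2^{-j}\le1.\]
So this polynomial is bounded by $2$ in absolute value on $[0,t_0]$. Markov's inequality for the derivative of a polynomial gives $|\varphi'(0)|\le4m^2/t_0=K\alpha$, which is (\ref{markov}).

Let $\Sigma_\pm=\{\sigma\in S_N:\ \pm(f(\pi\sigma)-f(\pi))>\eps\}$. By (\ref{markov}), for every law on $\Sigma_+$, some point is moved with probability larger than $\eps/K$. By the minimax theorem, there is a probability vector $w^+$ on $\{1,\dots,N\}$ such that for every $\sigma\in\Sigma_+$, the points moved by $\sigma$ have total weight larger than $\eps/K$. If $\Sigma_+$ is empty, then $w^+$ is arbitrary. We obtain $w^-$ from $\Sigma_-$ in the same way. Give the edge between $i$ and $\pi(i)$ the weight $(w^+(i)+w^-(i))/2$. This edge is missing from $\pi\sigma$ exactly when $\sigma$ moves $i$, so (\ref{cert}) holds with $\gamma=\eps/2K$.

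\subsection{The proof of Corollary \ref{cordense}}

Let $g$ be the tree given by Theorem \ref{thm1} for $\eta=2^{-\kappa}\eps$, and let $m$ be its depth. We may assume that its outputs are in $[0,1]$. The set where $|f-g|>\eps$ has probability at most $\eps$ for both $\pi$ and $\xi$. Hence
\[|\EE f(\xi)-\EE f(\pi)|\le4\eps+|\EE g(\xi)-\EE g(\pi)|.\]
If $B$ is the set of edges revealed at a leaf, then $\PP(B\subseteq\pi)\ge N^{-m}$. Since $\xi$ is $\delta$-dense, we get
\[\PP(B\subseteq\pi)\ge N^{-\delta m}\,\PP(B\subseteq\xi).\]
So the total variation distance between the leaves reached by $\xi$ and $\pi$ is at most $1-N^{-\delta m}\le\delta m\log N$. This bounds $|\EE g(\xi)-\EE g(\pi)|$, and the corollary follows from the bound on $m$.

\end{document}
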